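\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{sk}{Skutin's theorem}
\newtheorem{lm}{Lemma}
\newtheorem{st}{Proposition}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathfrak{T}}
\newcommand{\Tn}{\mathfrak{T}_{\mathbf n}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\LND}{LND}
\DeclareMathOperator{\LFD}{LFD}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\begin{center}
{\large\bf Groups of locally finite automorphisms\\ and maximal Lie algebras of locally finite derivations}
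\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Throughout, $\K$ is a field of characteristic zero and $B$ is a commutative unital $\K$-algebra. A set of linear operators on a vector space is \emph{locally finite} if every vector lies in a finite-dimensional subspace stable under the whole set. We write $\LFD(B)$ for the set of derivations which are locally finite individually, and $\LND(B)$ for the set of locally nilpotent derivations. An automorphism $\gamma$ is \emph{unipotent} if $\gamma-1$ is locally nilpotent, that is, if $\gamma=\exp D$ with $D\in\LND(B)$.

In answer to questions of Freudenburg \cite[11.7]{Fr}, Skutin \cite{Sk} proved that
$$\T=\K\partial_1\oplus\K[x_1]\partial_2\oplus\ldots\oplus\K[x_1,\ldots,x_{n-1}]\partial_n$$
is, up to conjugation, the only maximal Lie algebra in $\LND(\K[x_1,\ldots,x_n])$ with kernel $\K$. His proof derives a simultaneous property of a family of operators from a property of its individual members. It uses both the linear structure of the family and the nilpotency of its members, which suggests two questions.

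\begin{que}
Does the theorem hold for an abstract group of unipotent automorphisms? More generally, is a finitely generated group of locally finite automorphisms a locally finite set?
\end{que}

\begin{que}
Which Lie algebras take the place of $\T$ when $\LND$ is enlarged to $\LFD$?
\end{que}

Kraft and Zaidenberg \cite[Theorem D]{KZ} triangularized increasing unions of unipotent algebraic groups having a dense orbit in affine space. Perepechko \cite{Pe} showed that, over an uncountable algebraically closed field, a group of unipotent automorphisms generated by $\mathbb G_a$-subgroups is such an increasing union, and he left the case of an arbitrary group open. Solvable groups generated by algebraic families are studied in \cite{CKRS}. The second half of Question 1 is the affine form, in any dimension, of a question of Favre \cite{Fa} on the plane Cremona group. For surfaces it was settled by Lonjou, Przytycki and Urech \cite{LPU}, after work of Cantat. For torsion groups see \cite{BL,BPZ}.

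For Lie algebras, Belabbas \cite{Be} proved that a finitely generated Lie algebra contained in $\LFD(B)$ is a locally finite set when $B$ is finitely generated. The solvable case is due to Chitayat, Daigle and Regeta \cite{CDR}. These theorems do not apply directly to a group $\Gamma$: the hypothesis on $\Gamma$ concerns products, and says nothing a priori about sums and brackets of logarithms.

Our main result answers Question 1 in every dimension and over every field of characteristic zero.

\begin{thm}\label{t:group}
Let $B$ be a finitely generated $\K$-algebra, and let $\Gamma\subseteq\Aut(B)$ be any subgroup each of whose elements is locally finite.
\begin{enumerate}
\item[\rm(a)] Every finitely generated subgroup of $\Gamma$ is a locally finite set of operators. In other words, it has bounded degree and lies in a linear algebraic group acting on $\Spec B$.
\item[\rm(b)] If all elements of $\Gamma$ are unipotent, their logarithms generate a Lie algebra contained in $\LND(B)$. If, moreover, $B$ is a domain and $B^\Gamma=\K$, then $B$ is a polynomial algebra and $\Gamma\subseteq\exp\T$ in suitable coordinates.
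\end{enumerate}
\end{thm}

In particular, a maximal group of unipotent automorphisms of $\K[x_1,\ldots,x_n]$ is conjugate to the unitriangular group $\exp\T$ exactly when it has no nonconstant invariants. Finite generation of the subgroup is necessary in (a), as the group of all maps $(x,y)\mapsto(x,y+f(x))$ shows. We do not treat birational maps or positive characteristic.

To answer Question 2, let $\mathbf n=(n_1,\ldots,n_r)$ be a sequence of positive integers with sum $n\ge1$. Divide $x_1,\ldots,x_n$ into consecutive blocks of these sizes. Let $V_i$ be the linear span of the $i$th block, and put $B_0=\K$, $B_i=\K[V_1,\ldots,V_i]$ and
$$\Tn=\{D\in\Der(\K[x_1,\ldots,x_n]) \mid D(V_i)\subseteq V_i+B_{i-1}\text{ for all }i\}.$$
Call a Lie algebra $\A\subseteq\Der(B)$ \emph{transitive} if $B\A=\Der(B)$. This condition takes the place of the condition $\ker\A=\K$.

\begin{thm}\label{t:max}
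The $2^{n-1}$ Lie algebras $\Tn$ are maximal Lie algebras in $\LFD(\K[x_1,\ldots,x_n])$, and no two of them are conjugate. Every transitive Lie algebra in $\LFD(\K[x_1,\ldots,x_n])$ is conjugate to a subalgebra of one of them. Thus a maximal Lie algebra in this set is conjugate to some $\Tn$ if and only if it is transitive.
\end{thm}

We deduce it from Theorem~\ref{t:lie} below, which extends both \cite[Theorem 6]{Sk} and, for domains, the theorem of Belabbas.

The idea behind Theorem~\ref{t:group} is the following. Let $X=\Spec B$ be irreducible of dimension $n$. Modulo a large prime $p$, the stabilizer of a point and a tangent frame is a $p$-group of index at most $p^{n^2+n+1}$. Since $|X(\mathbb F_p)|<p^{n+1}$, it acts on $X(\mathbb F_p)$ with derived length at most $n$. A point count turns the bound on the index into a bound on a codimension in the Lie algebra attached to $\Gamma$, and this forces the Lie algebra to be finite-dimensional.

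\section{Auxiliary statements}

We use the following notation.

--- $\ker S$ is the common kernel of a set of operators $S$.

--- $\delta_0(y_1)=y_1$ and $\delta_{s+1}=[\delta_s(y_1,\ldots,y_{2^s}),\delta_s(y_{2^s+1},\ldots,y_{2^{s+1}})]$ are the multilinear Lie polynomials expressing solvability. The group words $w_s$ are defined in the same way from the commutator $aba^{-1}b^{-1}$.

--- $\mathcal U$ is a fixed nonprincipal ultrafilter on $\mathbb N$. ``Almost all $j$'' refers to $\mathcal U$.

\begin{definition}[\cite{Sk}]
A set $S$ of operators on $V$ is \emph{locally nilpotent} if, whatever $v\in V$ and $D_1,D_2,\ldots\in S$ are chosen, the sequence $D_k\cdots D_1v$ reaches zero.
\end{definition}

Such a set clearly annihilates a nonzero vector in every nonzero $S$-stable subquotient of $V$. We shall use \cite[Theorem 6 and the proposition following it]{Sk}:

\begin{sk}
Let $B$ be a domain of finite transcendence degree over $\K$, and let $\N\subseteq\LND(B)$ be a Lie algebra. Then $\N$ is a locally nilpotent set. If $\ker\N=\K$, then $B$ is a polynomial algebra and $\N\subseteq\T$ in suitable coordinates.
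\end{sk}

\begin{lm}\label{l:ext}
If a finite set $S$ of operators on $V$ is locally finite on a stable subspace $U$ and on $V/U$, then it is locally finite on $V$.
\end{lm}

\begin{proof}
Any vector lies in a finite-dimensional $W$ with $S(W)\subseteq W+U$. As $S$ is finite, $S(W)\subseteq W+W'$ for a finite-dimensional stable $W'\subseteq U$. Then $W+W'$ is stable.
\end{proof}

\begin{lm}\label{l:pbw}
Let a Lie algebra $L=\K e_1+\ldots+\K e_m+L_0$ act on $V$, where $L_0$ is a subalgebra and each $e_i$ is locally finite on $V$. Then a vector $v$ annihilated by $L_0$ generates a finite-dimensional submodule.
\end{lm}

\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem this submodule is $\K[e_1]\cdots\K[e_m]v$.
\end{proof}

Call a Lie algebra \emph{admissible} if it is finitely generated and is spanned by elements $e$ with $\ad e$ locally finite. Quotients and scalar extensions of admissible algebras are admissible. The next two lemmas adapt an argument of \cite{Be}, where a solvable subalgebra of finite codimension is available.

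\begin{lm}\label{l:fg}
An ideal $I$ of finite codimension in an admissible Lie algebra $L$ is finitely generated as a Lie algebra.
\end{lm}

\begin{proof}
Write $L=E\oplus I$, where $E$ has a basis $e_1,\ldots,e_m$ with all $\ad e_i$ locally finite. Choose a finite-dimensional $V\subseteq I$ such that $E+V$ generates $L$ and contains $[E,E]$. Call $\ad e_{i_1}\cdots\ad e_{i_r}(v)$, with $v\in V$, a word of length $r$. The words with $i_1\le\ldots\le i_r$ span a finite-dimensional space. Let $J\subseteq I$ be the subalgebra they generate.

Every word lies in $J$, by induction on its length. Indeed, interchanging two adjacent operators changes a word by the expression in which the pair is replaced by $\ad e+\ad v'$, for some $e\in E$ and $v'\in V$. The part with $\ad e$ is a combination of shorter words. By the Leibniz rule, the part with $\ad v'$ is a sum of brackets of shorter words.

Hence $[E,J]\subseteq J$. So $E+J$ is a subalgebra containing $E+V$, whence $E+J=L$ and $J=I$.
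\end{proof}

\begin{lm}\label{l:crit}
Let $L$ be admissible. Suppose that there are $c$ and $s$ such that every finite-dimensional subspace of $L$ contains a subspace of codimension at most $c$ on which $\delta_s$ vanishes identically. Then $\dim L<\infty$.
\end{lm}

\begin{proof}
Exhaust $L$ by finite-dimensional subspaces $U_1\subseteq U_2\subseteq\ldots$, and choose linear maps $f_j\colon U_j\to\K^c$ such that $\delta_s$ vanishes on $\ker f_j$. Let $\K'$ be the ultrapower of $\K$ along $\mathcal U$. Then $U_i\otimes\K'$ is the ultrapower of $U_i$, so the $f_j$ define a $\K'$-linear map $L\otimes\K'\to(\K')^c$. An element of its kernel is represented by a sequence whose $j$th term lies in $\ker f_j$ for almost all $j$. Hence $\delta_s$ vanishes on this kernel. After extending scalars, we may thus assume that $\delta_s$ vanishes on a subspace of finite codimension in $L$.

Suppose that $\dim L=\infty$. By Lemma~\ref{l:fg}, the union of a chain of ideals of infinite codimension has infinite codimension. Factoring out a maximal such ideal, we may assume that every nonzero ideal of $L$ has finite codimension. Take the least $s$ for which $\delta_s$ vanishes on some subspace $S$ of finite codimension; then $s\ge1$.

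For a subspace $T\subseteq S$ of finite codimension, let $\Delta(T)$ be the span of the values of $\delta_{s-1}$ on $T$, and let $C(T)$ be the centralizer of $\Delta(T)$ in $L$. Then $\Delta(T)\ne0$ and $\Delta(T)\subseteq C(T)$. The subalgebras $C(T)$ form a directed family; let $I\neq0$ be their union.

For $x\in L$ the subspace $T'=\{y\in T\mid[x,y]\in T\}$ has finite codimension, and $[x,\Delta(T')]\subseteq\Delta(T)$. The Jacobi identity gives $[x,C(T)]\subseteq C(T')$, so $I$ is an ideal. By Lemma~\ref{l:fg} it is finitely generated, and therefore equals some $C(T)$. Its centre contains $\Delta(T)$, so it is a nonzero abelian ideal of $L$. This ideal has finite codimension, and by Lemma~\ref{l:fg} it also has finite dimension. This is a contradiction.
\end{proof}

The next lemma is a form of a classical estimate for multiplicative orders.

\begin{lm}\label{l:primes}
Let $R$ be a finitely generated subring of $\K$, let $0\ne r\in R$, and let $\lambda_1,\ldots,\lambda_m\in R^\times$ have infinite order. For infinitely many primes $p$ there is a homomorphism $R\to\mathbb F_p$ under which $r$ remains nonzero and every $\lambda_i$ has order greater than $p^{1/3}$.
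\end{lm}

\begin{proof}
Replace $R$ by $R[1/r]$. By Noether normalization, $R\otimes\mathbb Q$ is a finite module, say with $d$ generators, over a polynomial ring over $\mathbb Q$. So the closed points of degree at most $d$ are dense in $\Spec(R\otimes\mathbb Q)$. Choose $e\ge1$ with $\zeta^e=1$ for all roots of unity $\zeta$ of degree at most $d$, and take such a point at which $\prod_i(\lambda_i^e-1)\ne0$. We obtain a homomorphism $R\to\mathcal O_E[1/a]$, where $E$ is a number field and $a\in\mathbb N$, sending each $\lambda_i$ to an element $\alpha_i/a$ of infinite order with $\alpha_i\in\mathcal O_E$.

The nonzero integer $a\prod_i\prod_{1\le l\le y^{1/3}}N_{E/\mathbb Q}(\alpha_i^l-a^l)$ has absolute value $\exp O(y^{2/3})$, hence has $O(y^{2/3})$ prime divisors. By the prime ideal theorem, at least a positive multiple of $y/\log y$ primes $p\le y$ lie under a prime of $\mathcal O_E$ with residue field $\mathbb F_p$. Each of them that does not divide this integer has the required property.
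\end{proof}

\section{Basic properties of locally finite automorphisms}\label{s:aut}

In this section $\K$ is algebraically closed and $B$ is a finitely generated domain of dimension $n\ge1$.

Let $\gamma\in\Aut(B)$ be locally finite, and let $V$ be a finite-dimensional stable subspace generating $B$. The Zariski closure $H_\gamma$ of $\langle\gamma\rangle$ in $\mathrm{GL}(V)$ is a group of automorphisms of $B$ that does not depend on $V$. It acts rationally on $B$ and on $\Der(B)\subseteq\mathrm{Hom}(V,B)$. So its Lie algebra $\h_\gamma\subseteq\Der(B)$ is locally finite on both spaces. If $H_\gamma$ is connected, then $\gamma$, $H_\gamma$ and $\h_\gamma$ have the same stable subspaces in each of them.

By the Jordan decomposition, $H_\gamma$ is the product of $\mathbb G_a^e$, $e\le1$, and a diagonalizable group. Evaluation at $\gamma$ identifies the character group of $H_\gamma$ with the group $\Lambda_\gamma\subseteq\K^\times$ of ratios of eigenvalues of $\gamma$ on $B$. Thus $H_\gamma$ is connected if and only if $\Lambda_\gamma$ is torsion-free. Eigenvectors with multiplicatively independent eigenvalues are algebraically independent, so $\dim H_\gamma\le n+1$.

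A \emph{model} for a finitely generated group $\Gamma\subseteq\Aut(B)$ consists of a finitely generated subring $R\subseteq\K$ and a finitely generated $\Gamma$-stable $R$-subalgebra $A\subseteq B$, free over $R$, with $A\otimes_R\K=B$. To obtain one, spread out $B$, the generators of $\Gamma$ and their inverses, and use generic freeness. The ring $R$ may be enlarged at will. We put $\K_0=\Frac R$.

The next two lemmas use congruence subgroups in the manner of Bass and Lubotzky \cite{BL}.

\begin{lm}\label{l:period}
Let $C$ be a domain of any characteristic, finitely generated as a ring, and let $\m$ be a maximal ideal of residue characteristic $p$. If an automorphism $\gamma$ satisfies $(\gamma-1)C\subseteq\m^2$, then the length of every finite orbit of $\gamma$ in $\Frac C$ is a power of $p$.
\end{lm}

\begin{proof}
We have $(\gamma-1)\m^l\subseteq\m^{l+1}$ for all $l$. So $\gamma$ acts unipotently, and hence with $p$-power order, on each of the finite abelian $p$-groups $C/\m^l$. If $a/b$ has a finite orbit, then $\gamma^{p^k}(a/b)$ takes the same value $a'/b'$ for infinitely many $k$. Reducing $b'\gamma^{p^k}(a)=a'\gamma^{p^k}(b)$ modulo $\m^l$ for large $k$, we get $b'a-a'b\in\bigcap_l\m^l=0$. Hence some $\gamma^{p^k}$ fixes $a/b$.
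\end{proof}

\begin{lm}\label{l:neat}
A finitely generated group $\Gamma$ of locally finite automorphisms of $B$ has a subgroup $\Gamma'$ of finite index such that $H_\gamma$ is connected for every $\gamma\in\Gamma'$.
\end{lm}

\begin{proof}
Take a model and maximal ideals $\m_1,\m_2\subset A$ with different residue characteristics. Let $\Gamma'$ be the common stabilizer of the two projections $A\to A/\m_i^2$. It has finite index, since there are only finitely many homomorphisms from $A$ to a finite ring. By Lemma~\ref{l:period}, each $\gamma\in\Gamma'$ fixes all its periodic elements in $\Frac A$.

Let $\zeta\in\Lambda_\gamma$ be a root of unity. The eigenvalues of $\gamma$ lie in the algebraic closure $\overline{\K}_0\subseteq\K$ and have eigenvectors in $A\otimes_R\overline{\K}_0$. So $\gamma f=\zeta f$ for some nonzero $f$ in the field $\Frac(A)\otimes_{\K_0}\overline{\K}_0$. The coordinates of $f$ with respect to a $\K_0$-basis of $\overline{\K}_0$ are periodic, hence fixed. Therefore $\zeta=1$.
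\end{proof}

The following proposition is the main step. What matters is that $c$ does not depend on $N$.

\begin{st}\label{p:main}
Let $\gamma_1,\ldots,\gamma_N$ generate a group $\Gamma$ of locally finite automorphisms of $B$, and let all $H_i=H_{\gamma_i}$ be connected. Then $\delta_n$ vanishes on a subspace of $\h_{\gamma_1}+\ldots+\h_{\gamma_N}$ of codimension at most
$$c=3\cdot2^n(n+1)(n^2+n+1).$$
\end{st}

\begin{proof}
Put $H=H_1\times\ldots\times H_N$ and $q=2^n$. We may assume that all $\gamma_i\ne1$ and that $\dim H>c$. Take a model for $\Gamma$, put $X=\Spec A$, and enlarge $R$ until the following hold:
\begin{itemize}
\item each $H_i=\mathbb G_m^{r_i}\times\mathbb G_a^{e_i}$ acts on $A$ over $R$, and $\gamma_i\in H_i(R)$ has additive coordinate $1$ if $e_i=1$;
\item $X\to\Spec R$ has geometrically integral fibres of dimension $n$, and has a section through its smooth locus;
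\item $X$ is finite over $\mathbb A^n_R$.
\end{itemize}

\emph{Step 1. A closed condition.}
For an $R$-algebra $C$ and $z\in H(C)$, let $g(z)\in\Aut_C(A\otimes_RC)$ be the composition, in order, of the $N$ components of $z$. Identify the tangent spaces of $H$ with $\Lie H$ by translation. A tangent vector $v$ at $z$ is a point $z+\varepsilon v\in H(C[\varepsilon]/(\varepsilon^2))$, and
$$g(z)^{-1}g(z+\varepsilon v)=1+\varepsilon\,\omega_z(v)$$
defines a derivation $\omega_z(v)$ of $A\otimes_RC$. Its matrix entries in an $R$-basis of $A$ are regular in $z$ and linear in $v$.

Consider the pairs $(z,E)$ such that $E\subseteq\Lie H$ has codimension $c$ and $\delta_n$ vanishes on $\omega_z(E)$. They form a closed subset, defined over $\K_0$, of the product of $H$ and a Grassmannian. Its projection $Y\subseteq H_{\K_0}$ is closed, because the Grassmannian is proper. Since $\omega_1$ maps $\Lie H$ onto $\sum\h_{\gamma_i}$, it suffices to prove that $Y=H_{\K_0}$. Assume the contrary.

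\emph{Step 2. Reduction modulo primes.}
Enumerate the countable sets $R\setminus\{0\}$ and $\bigcup_i\Lambda_{\gamma_i}\setminus\{1\}\subseteq R^\times$, and apply Lemma~\ref{l:primes} to their initial segments. We get homomorphisms $\varphi_j\colon R\to\mathbb F_{p_j}$ with $p_j\to\infty$ and with the following properties. Every nonzero element of $R$ has nonzero image for large $j$. Every $\lambda\in\Lambda_{\gamma_i}\setminus\{1\}$ has image of order greater than $M_j=\lfloor p_j^{1/3}\rfloor$ for large $j$.

Fix a large $j$ and write $p=p_j$. Let $\Gamma_j$ be the image of $\Gamma$ in the automorphism group of the domain $A_j=A\otimes_R\mathbb F_p$. For $\gamma\in\Gamma$, the $\gamma$-orbit of an element of $A$ spans a finite-dimensional subspace of $B$, so it involves only finitely many elements of an $R$-basis of $A$. Hence all orbits of $\gamma$ in $A_j$ are finite.

Let $\m\subset A_j$ be the ideal of a smooth $\mathbb F_p$-point, and put
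$$P_j=\{\gamma\in\Gamma_j\mid(\gamma-1)A_j\subseteq\m^2\}.$$
By Lemma~\ref{l:period}, applied to generators of $A_j$, every element of $P_j$ has $p$-power order. As $X$ is finite over $\mathbb A_R^n$, we have $|X(\mathbb F_p)|=O(p^n)$, so $|X(\mathbb F_p)|<p^{n+1}$. Since $P_j$ is the stabilizer of a smooth point together with a basis of its tangent space,
\begin{equation}\label{e:index}
[\Gamma_j:P_j]\le p_j^{\,n^2+n+1}.
\end{equation}
The orbits of $P_j$ on $X(\mathbb F_p)$ have sizes $p^m$ with $m\le n$. A Sylow $p$-subgroup of the symmetric group on $p^m$ points is an iterated wreath product of $m$ cyclic groups, and so has derived length at most $m$. Therefore
\begin{equation}\label{e:law}
\text{all values of $w_n$ on $P_j$ act trivially on $X(\mathbb F_{p_j})$.}
\end{equation}

\emph{Step 3. Counting.}
Let $F=\prod_{\mathcal U}\mathbb F_{p_j}$. The $\varphi_j$ embed $R$, and hence $\K_0$, in $F$. A set of $F$-points is \emph{internal} if it is an ultraproduct $S=\prod_{\mathcal U}S_j$ of sets of $\mathbb F_{p_j}$-points. For example, the $F$-points of a closed $F$-subvariety form an internal set. Put
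$$\ell(S)=\lim_{\mathcal U}\frac{\log|S_j|}{\log M_j},\qquad \ell(\varnothing)=-\infty.$$
This is a coarse pseudofinite dimension in the sense of \cite{Hr}. We need two elementary properties. First, $\ell(S\cup S')=\max(\ell(S),\ell(S'))$. Second, if a coordinate projection maps $S$ into $S'$ and all its fibres have $\ell\le a$, then $\ell(S)\le\ell(S')+a$. To see the latter, choose a largest fibre for each $j$.

Let $Q_i\subseteq H_i(F)$ be the ultraproduct of the sets $\{\varphi_j(\gamma_i)^a\mid1\le a\le M_j\}$, and let $Q=Q_1\times\ldots\times Q_N$. For large $j$ these $M_j$ powers are distinct, so $\ell(Q_i)=1$ and $\ell(Q)=N$. We claim that every proper closed subset $Z\subset (H_i)_F$ of dimension at most $d$ satisfies
\begin{equation}\label{e:one}
\ell(Z\cap Q_i)\le1-2^{-d}.
\end{equation}
This is clear for $d=0$. For $d>0$ we may assume that $Z$ is irreducible and that $S=Z\cap Q_i$ has $\ell(S)>0$. Sort the pairs of elements of $S_j$ by the difference of their exponents. For almost all $j$ we find $1\le b_j<M_j$ with
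$$|S_j\cap\varphi_j(\gamma_i)^{b_j}S_j|\ge\frac{|S_j|(|S_j|-1)}{2M_j}.$$
Let $t\in H_i(F)$ be the point $(\varphi_j(\gamma_i)^{b_j})_j$. By the choice of the $\varphi_j$, no nontrivial character of $H_i$ equals $1$ at $t$. The additive coordinate of $t$, if present, is nonzero. As $F$ has characteristic zero, $t$ generates a Zariski dense subgroup of $(H_i)_F$. Hence $tZ\ne Z$, and $\dim(Z\cap tZ)\le d-1$. By induction $2\ell(S)-1\le1-2^{-(d-1)}$, which is \eqref{e:one}.

Put $\theta=2^{-n}/(n+1)$. We claim next that every closed subset $Z\subseteq H_F$ of codimension at least $b$ satisfies
\begin{equation}\label{e:many}
\ell(Z\cap Q)\le N-\theta b.
\end{equation}
We use induction on the number of factors; the cases $N=0$ and $b\le0$ are trivial. Let $\pi$ be the projection to the first $N-1$ factors, and let $Z'=\{y\mid\{y\}\times H_N\subseteq Z\}$. This closed set has codimension at least $b$, so the part of $Z\cap Q$ lying over it has $\ell\le(N-1-\theta b)+1$. Over any other $F$-point the fibre of $Z$ is a proper closed subset of $H_N$, of dimension at most $n$. The closure of $\pi(Z)$ has codimension at least $b-n-1$. By induction and \eqref{e:one}, the rest of $Z\cap Q$ has
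$$\ell\le\bigl(N-1-\theta(b-n-1)\bigr)+(1-2^{-n})=N-\theta b.$$
This proves \eqref{e:many}.

\emph{Step 4. Passing to tangent vectors.}
Since $Y$ is a proper closed subset, \eqref{e:many} gives $\ell(Q\setminus Y)=N$. For each $j$, the map $g$ sends the $j$th component of $Q\setminus Y$ into $\Gamma_j$. Let $S_j$ be a largest part of this component that is sent into a single left coset of $P_j$. By \eqref{e:index}, the internal set $S=\prod_{\mathcal U}S_j\subseteq Q\setminus Y$ has
$$\ell(S)\ge N-3(n^2+n+1).$$
Let $Z\subseteq H_F$ be its Zariski closure, with the reduced structure. By \eqref{e:many}, $Z$ has codimension at most $c$. Fix $z\in S$ on a component of $Z$ of maximal dimension. Then the tangent space $T_zZ$ has codimension at most $c$.

Let $z_1,\ldots,z_q\in S$. By \eqref{e:law}, the left side of
\begin{equation}\label{e:word}
w_n\bigl(g(z)^{-1}g(z_1),\ldots,g(z)^{-1}g(z_q)\bigr)=1
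\end{equation}
fixes every point of $X(F)$. Over an infinite ultraproduct of finite fields, the rational points of a geometrically integral variety are Zariski dense; this follows from the Lang--Weil estimates, see \cite{Ax}. So \eqref{e:word} holds in $\Aut_F(A\otimes_RF)$.

Now \eqref{e:word} is a system of polynomial equations in $z_1,\ldots,z_q$. Since $F[Z]$ embeds in the ring of functions on $S$, the ring $F[Z]^{\otimes q}$ embeds in the ring of functions on $S^q$. Thus \eqref{e:word} holds on the scheme $Z^q$. Evaluate it at $z_i=z+\varepsilon_iv_i$, where $v_i\in T_zZ$, over the ring $F[\varepsilon_1,\ldots,\varepsilon_q]/(\varepsilon_1^2,\ldots,\varepsilon_q^2)$. When $\alpha^2=\beta^2=0$, the group commutator of $1+\alpha D$ and $1+\beta D'$ is $1+\alpha\beta[D,D']$. We obtain
$$1+\varepsilon_1\cdots\varepsilon_q\,\delta_n\bigl(\omega_z(v_1),\ldots,\omega_z(v_q)\bigr)=1.$$
So $\delta_n$ vanishes on $\omega_z(T_zZ)$, and $z\in Y$. This contradicts $z\in S\subseteq Q\setminus Y$.
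\end{proof}

\section{Proof of Theorem \ref{t:group}}

\begin{proof}[Proof of \rm(a)]
We may assume that $\Gamma$ is finitely generated. Local finiteness of a group of operators is unaffected by extension of scalars and by passage to or from a subgroup of finite index. In particular, we may assume that $\K$ is algebraically closed.

First let $B$ be a domain; the case $B=\K$ is trivial. By Lemma~\ref{l:neat} we may assume that $H_\gamma$ is connected for all $\gamma\in\Gamma$. Let $\sigma_1,\ldots,\sigma_m$ generate $\Gamma$. Let $L$ be the Lie algebra generated by the $\h_{\sigma_i}$, and let $L'$ be the span of all the spaces $\gamma\h_{\sigma_i}\gamma^{-1}=\h_{\gamma\sigma_i\gamma^{-1}}$, $\gamma\in\Gamma$.

The space $L$ is stable under each $\ad\h_{\sigma_i}$, hence under $\Gamma$, so $L'\subseteq L$. The space $L'$ is stable under $\Gamma$, hence under each $\ad\h_{\sigma_i}$, so $L\subseteq L'$. Thus $L=L'$ is admissible, and each of its finite-dimensional subspaces lies in a sum to which Proposition~\ref{p:main} applies. By Lemma~\ref{l:crit}, $\dim L<\infty$. By Lemma~\ref{l:pbw} with $L_0=0$, the algebra $L$ is locally finite on $B$. Every $L$-stable subspace of $B$ is stable under all $H_{\sigma_i}$, so $\Gamma$ is locally finite.

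Now suppose that the assertion fails for some $B$ which is not a domain. Choose an ideal $I$ maximal with the property that some subgroup of finite index preserves $I$ and is not locally finite on $B/I$. Replace $B$ by $B/I$ and $\Gamma$ by that subgroup. Let $\mathfrak p$ be maximal among the finitely many associated primes of $B$. Shrinking $\Gamma$ again, we may assume that it preserves $\mathfrak p$.

Then $M=\mathrm{Ann}(\mathfrak p)$ is a nonzero stable ideal, and a finitely generated torsion-free $B/\mathfrak p$-module. Put $E=\Frac(B/\mathfrak p)$. The subalgebra of $\mathrm{Sym}_E(M\otimes_{B/\mathfrak p}E)$ generated by $B/\mathfrak p$ and $M$ is a finitely generated domain, on which $\Gamma$ acts by locally finite automorphisms. By the case already proved, $\Gamma$ is locally finite on $M$. It is locally finite on $B/M$ by the maximality of $I$. Lemma~\ref{l:ext}, applied to the generators and their inverses, gives a contradiction.
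\end{proof}

\begin{proof}[Proof of \rm(b)]
By (a), a finitely generated subgroup of $\Gamma$ preserves a finite-dimensional subspace $V$ generating $B$. By Kolchin's theorem on groups of unipotent matrices, it is unitriangular in some basis of $V$. The Lie algebra generated by the logarithms of its elements is then strictly triangular on $V$, and so lies in $\LND(B)$. Taking the union over all such subgroups, we see that the Lie algebra $\N$ generated by $\log\Gamma$ lies in $\LND(B)$. Since $\ker\N=B^\Gamma$, the last assertion follows from Skutin's theorem.
\end{proof}

\section{Basic properties of Lie algebras in $\LFD(B)$}

\begin{thm}\label{t:lie}
Let $B$ be a domain of finite transcendence degree over $\K$, and let $\A\subseteq\LFD(B)$ be a Lie algebra.
\begin{enumerate}
\item[\rm(a)] Every finitely generated subalgebra of $\A$ is a locally finite set.
\item[\rm(b)] If $B$ is finitely generated, then the common annihilator $\N(\A)$ of the finite-dimensional simple subquotients of the $\A$-module $B$ has finite codimension in $\A$. It is the largest ideal of $\A$ contained in $\LND(B)$.
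\item[\rm(c)] If $\A$ has an ideal $\N\subseteq\LND(B)$ with $\ker\N=\K$, then $B$ is a polynomial algebra, and $\A\subseteq\Tn$, $\N\subseteq\T$ for some $\mathbf n$ and suitable coordinates.
\end{enumerate}
\end{thm}

The case $\N=\A$ of (c) is \cite[Theorem 6]{Sk}, which we use in the proof. For finitely generated $B$, part (a) and the first assertion of the next lemma are due to Belabbas \cite{Be}. We use his device of vanishing to second order.

\begin{lm}\label{l:socle}
In the setting of Theorem~\ref{t:lie}, suppose that $B$ or $\A$ is finitely generated. Then $\A$ has a subalgebra $\A_0\subseteq\LND(B)$ of finite codimension, and every nonzero quotient of the $\A$-module $B$ has a finite-dimensional simple submodule.
\end{lm}

\begin{proof}
There is a finitely generated $\A$-stable subalgebra $C\subseteq\Frac B$ over which $B$ is algebraic. If $B$ is finitely generated, take $C=B$. Otherwise let $D_1,\ldots,D_m$ generate $\A$, and let $t_1,\ldots,t_n$ be a transcendence basis. The field generated by all $t_l$ and $D_it_l$ is separable algebraic over $\K(t_1,\ldots,t_n)$, so it is stable under all $D_i$. Take a finitely generated algebra with this fraction field, and invert a common denominator of the values of the $D_i$ on its generators.

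Every derivation of $B$ extends uniquely to an algebraic closure $\Omega$ of $\Frac B$, and the extension is $\overline\K$-linear. Choose a maximal ideal $\mathfrak n$ of $\overline C=\overline\K C\subseteq\Omega$ with regular local ring, and put $\m=\mathfrak n\cap C$. As $C/\m^2$ is finite-dimensional,
$$\A_0=\{D\in\A\mid D(C)\subseteq\m^2\}$$
is a subalgebra of finite codimension. Each $D\in\A_0$ raises the $\mathfrak n$-adic order. Hence $Du/u$ has positive order for every nonzero $u\in\Frac\overline C$.

Suppose that $D\in\A_0$ is not locally nilpotent. Then $D(W)=W$ for some nonzero finite-dimensional $W\subseteq B$. So there is a nonzero $f\in\overline\K W$ with $Df=\lambda f$ and $\lambda\in\overline\K^\times$. The $d$ conjugates of $f$ over $\Frac\overline C$ satisfy the same equation. Their product $u$ has $Du/u=d\lambda$, which has order zero. This contradiction shows that $\A_0\subseteq\LND(B)$.

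By Skutin's theorem, $\A_0$ annihilates a nonzero vector in every nonzero quotient of $B$. Lemma~\ref{l:pbw} now gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lie}]
(a) Assume that $\A$ is finitely generated, and let $U$ be the sum of the finite-dimensional submodules of $B$. By Lemma~\ref{l:ext}, $B/U$ has no nonzero finite-dimensional submodule. By Lemma~\ref{l:socle}, $U=B$.

(b) By Engel's theorem, an ideal contained in $\LND(B)$ annihilates every finite-dimensional simple subquotient, so it lies in $\N(\A)$. Conversely, let $D\in\N(\A)$, and let $U$ be the largest submodule on which $D$ is locally nilpotent. Then $B/U$ has no finite-dimensional simple submodule, so $U=B$.

Let $M$ be a finite direct sum of finite-dimensional simple subquotients, and let $\mathfrak g\supseteq\mathfrak g_0$ be the images of $\A\supseteq\A_0$ in $\mathfrak{gl}(M)$. Then $\mathfrak g$ is reductive and its centre consists of semisimple operators. The subalgebra $\mathfrak g_0$ consists of nilpotent operators, so it lies in the semisimple algebra $[\mathfrak g,\mathfrak g]$. By Engel's theorem it is isotropic for the trace form, which is nondegenerate on $[\mathfrak g,\mathfrak g]$. Hence $\dim\mathfrak g_0\le\frac12\dim\mathfrak g$, and $\dim\mathfrak g\le2\dim(\A/\A_0)$. If $M$ is chosen with $\dim\mathfrak g$ maximal, then $\mathfrak g=\A/\N(\A)$.

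(c) By Skutin's theorem $B$ is finitely generated, so Lemma~\ref{l:socle} applies. Start with $B_0=\K$. Given an $\A$-stable polynomial subalgebra $B_{i-1}\ne B$, let $y_1,\ldots,y_m\in B$ lift a basis of a finite-dimensional simple submodule of $B/B_{i-1}$. Their span $V_i$ satisfies $\A(V_i)\subseteq V_i+B_{i-1}$, and $\N(V_i)\subseteq B_{i-1}$ by (b). It suffices to show that the $y_a$ are algebraically independent over $B_{i-1}$. We may then put $B_i=B_{i-1}[V_i]$, and the process ends because the transcendence degree is finite.

Extend each $D\in\N$ from $B_{i-1}$ to the polynomial ring $B_{i-1}[T_1,\ldots,T_m]$ by $DT_a=Dy_a$. These extensions commute with all $\partial/\partial T_a$. They form a locally nilpotent set, since they preserve the filtration by degree and act coefficientwise on its quotients. The kernel of the evaluation $T_a\mapsto y_a$ is $\N$-stable. If it is nonzero, it contains a nonzero polynomial annihilated by $\N$, necessarily of positive degree.

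Differentiating this polynomial, we obtain a polynomial $\sum c_aT_a+c_0$ of degree one annihilated by $\N$. Then $c_1,\ldots,c_m\in\ker\N=\K$, and also $\sum c_ay_a+c_0\in\ker\N=\K$. This contradicts the linear independence of the $y_a$ modulo $B_{i-1}$.
\end{proof}

\section{Proof of Theorem \ref{t:max}}

Let $B=\K[x_1,\ldots,x_n]$. Each $\Tn$ is a Lie algebra containing all $\partial_i$, so it is transitive. By Lemma~\ref{l:ext} and induction on $i$, each of its elements is locally finite on $V_i+B_{i-1}$, and hence on $B_i$. Thus $\Tn\subseteq\LFD(B)$.

\emph{Maximality.}
Let $\Tn\subsetneq\A\subseteq\LFD(B)$, where $\A$ is a Lie algebra. Since $\A$ contains all $x_i\partial_i$, it is $\mathbb Z^n$-graded. It contains no nonzero homogeneous element of degree $e\in\mathbb Z_{\ge0}^n\setminus\{0\}$. Indeed, such an element $D=x^e\sum c_ix_i\partial_i$ raises degrees, so being locally finite it is locally nilpotent. Then $x_i\mid Dx_i$ forces $Dx_i=0$ for all $i$.

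Derivations of degree zero lie in $\Tn$. Therefore $\A\setminus\Tn$ contains a derivation $u\partial_i$, where $u$ is a monomial not involving $x_i$. Taking brackets with the $\partial_l$, we get $u'\partial_i\in\A$ for every monomial $u'$ dividing $u$. There are two cases.

If $u$ involves a variable $x_j$ from a later block than $x_i$, then $x_i^2\partial_j\in\Tn$, and $\A$ contains
$$[x_j\partial_i,\,x_i^2\partial_j]=2x_ix_j\partial_j-x_i^2\partial_i.$$
Otherwise $u$ is divisible by some $x_jx_l$, where $x_j$ lies in the block of $x_i$ and $j,l\ne i$ (possibly $j=l$). Then $x_i\partial_j\in\Tn$, and $\A$ contains
$$[x_i\partial_j,\,x_jx_l\partial_i]=x_i\,\partial_j(x_jx_l)\,\partial_i-x_jx_l\partial_j.$$
These brackets are nonzero and have the degrees of $x_i$ and of $x_l$ respectively, which is impossible.

\emph{Non-conjugacy.}
The ideal $\N=\{D\mid D(V_i)\subseteq B_{i-1}\text{ for all }i\}$ of $\Tn$ lies in $\T$, and it is the common annihilator of the simple modules $(V_i+B_{i-1})/B_{i-1}$. So $\N=\N(\Tn)$ by Theorem~\ref{t:lie}(b). We claim that
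$$\{f\in B\mid\N(f)\subseteq B_{i-1}\}=V_i+B_{i-1}.$$
Let $f$ lie in the left side. If $x_l$ is in the $i$th block and $x_j$ is in a later one, then both $\partial_jf$ and $x_l\partial_jf$ lie in $B_{i-1}$, so $\partial_jf=0$. Thus $f\in B_i$. All partial derivatives of $f$ lie in $B_{i-1}$, so $f\in V_i+B_{i-1}$. The reverse inclusion is clear. Hence the chain $B_0\subset\ldots\subset B_r$, and with it $\mathbf n$, is recovered from $\Tn$ without reference to coordinates.

\emph{Transitive subalgebras.}
Let $\A\subseteq\LFD(B)$ be a transitive Lie algebra. By Theorem~\ref{t:lie}(a), a finitely generated subalgebra $L\subseteq\A$ preserves a finite-dimensional subspace $V$ generating $B$. The automorphisms preserving $V$ form a linear algebraic group whose Lie algebra contains $L$. Let $G_L$ be its smallest algebraic subgroup with $L\subseteq\Lie G_L$, see \cite[\S7]{Bo}. It is connected, is defined over $\K$, and preserves every $L$-stable subspace of $B$. So it does not depend on $V$, and it increases with $L$. Therefore $\widehat\A=\bigcup_L\Lie G_L$ is a Lie algebra with $\A\subseteq\widehat\A\subseteq\LFD(B)$.

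By Theorem~\ref{t:lie}(b), we can take $L$ so large that $BL=\Der(B)$ and, for $G=G_L$, the algebra $\Lie G$ maps onto $\widehat\A/\N(\widehat\A)$. Let $U$ be the unipotent radical of $G$. Every finite-dimensional simple $\widehat\A$-subquotient of $B$ is simple over $\Lie G$, so it is annihilated by $\Lie U$. Hence $\Lie U\subseteq\N(\widehat\A)$.

All $G$-orbits in $\overline\K^{\,n}$ are open, so $G$ is transitive. We show that $U$ is transitive too. By the Lefschetz principle this may be checked over $\mathbb C$. If $G_0$ is a point stabilizer, then $G/G_0=\mathbb C^n$ is contractible, so $G_0\hookrightarrow G$ is a homotopy equivalence. For a connected complex linear algebraic group, the dimension of a Levi subgroup equals the real dimension of a maximal compact subgroup, which is the top degree of nonzero homology. So a Levi subgroup of $G_0$ has dimension $\dim G/U$. It meets $U$ trivially, whence $G=UG_0$, and $U$ is transitive.

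It follows that $\ker\N(\widehat\A)\subseteq\ker\Lie U=\K$. By Theorem~\ref{t:lie}(c), $\widehat\A$ is conjugate to a subalgebra of some $\Tn$, and so is $\A$. If $\A$ is maximal, this subalgebra is all of $\Tn$. \qed

\end{document}
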